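\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{|\partial_\theta|}

\begin{document}

\title{Generalized hydrodynamics and long-time asymptotics\\
for the defocusing integrable discrete\\
nonlinear Schr\"odinger equation without decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the equations of generalized hydrodynamics from the dynamics of the defocusing Ablowitz-Ladik lattice. The limit holds at all macroscopic times and for every sequence of initial values, random or not, whose conserved densities have a locally integrable macroscopic profile. It gives the long-time asymptotics of the conserved densities and their currents for periodic, almost periodic, random and step-like initial values. We also prove that local generalized Gibbs states are propagated in the sense of relative entropy.
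\end{abstract}

\tableofcontents
\bigskip
\hrule

\section{Introduction}

This paper is about the large scale behavior of the defocusing integrable discrete nonlinear Schr\"odinger equation (IDNLS) of Ablowitz and Ladik \cite{AL},
\begin{equation}
 i\frac{d}{dt}R_n+(R_{n+1}-2R_n+R_{n-1})-|R_n|^2(R_{n+1}+R_{n-1})=0,
 \label{eq:IDNLS}
\end{equation}
where $n\in\mathbb Z$ and $|R_n|<1$. No decay is assumed as $n\to\pm\infty$.

Decaying solutions are well understood. Using the method of Deift and Zhou \cite{DZ}, Yamane \cite{Y1} showed that in $|n|<2t$ the solution is asymptotically a sum of two oscillations of size $t^{-1/2}$. They correspond to the two wave numbers $\theta$ at which the linear group velocity
\[
 v_0(\theta)=2\sin\theta
\]
equals $n/t$. The other regions are treated in \cite{Y2}, and weaker decay conditions in \cite{CFH,Stewart}. For the continuous equation with $L^2$ data see \cite{Chen}.

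When the mass has positive density, the waves never separate and their velocities are changed by the interaction. \textit{Generalized hydrodynamics} (\cite{CDY,BCDF}; see also the kinetic equation of \cite{El}) predicts what happens on the scale $n\sim t\to\infty$. Spohn \cite{Spohn} worked out the prediction for \eqref{eq:IDNLS}, assuming that the solution stays locally in a generalized Gibbs ensemble. The unknowns are the local average $m(x,t)$ of $-\log(1-|R_n|^2)$ and the local density of states $\rho(x,t)$ of the Lax matrix, which is a probability measure on the circle. In our normalization the equations are
\begin{equation}
 \partial_t m-\partial_x\int v_0\,d\rho=0,\qquad
 \partial_t\rho+\partial_x(v\rho)=0.
 \label{eq:GHD}
\end{equation}
The \textit{effective velocity} $v$ is determined by $\int v\,d\rho=0$ and
\begin{equation}
 m\,v(\theta)=v_0(\theta)-\int v_0\,d\rho
 +2\int\log|e^{i\theta}-e^{i\theta'}|\,\bigl(v(\theta')-v(\theta)\bigr)\,d\rho(\theta').
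 \label{eq:veff}
\end{equation}

Limits of this type have been proved for hard rods \cite{BDS} and for the box-ball system \cite{CS}. For special slowly varying initial values there is the theory of Lax and Levermore \cite{LL}, adapted to the Toda lattice by Deift and McLaughlin \cite{DM}. For the Toda lattice in thermal equilibrium, Aggarwal \cite{A1,A2} proved the formula for the effective velocity, and fluctuations are studied in \cite{AN}. The Gibbs ensembles of \eqref{eq:IDNLS} themselves were analyzed in \cite{GM,MM}. As far as we know, \eqref{eq:GHD}-\eqref{eq:veff} has not been derived from the dynamics before, and neither has its Toda analogue for thermal states out of equilibrium. The usual obstacle is the assumption of local equilibrium. For non-integrable Hamiltonian systems it has been justified after adding noise (\cite{OVY}).

We prove Spohn's prediction without this assumption. Our results, stated precisely in \S\ref{sec:main}, are the following.
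\begin{itemize}
\item If the conserved densities have a macroscopic profile at time $0$, then they have one at every macroscopic time. It solves \eqref{eq:GHD}-\eqref{eq:veff} and is determined by the initial profile. This statement is deterministic.
\item For a single solution whose initial densities have averages at $\pm\infty$, the transport of every conserved quantity is self-similar as $t\to\infty$. For independent rotation invariant data the profile is found from one scalar equation on the circle.
\item A local generalized Gibbs state stays one, up to relative entropy $o(N)$ on $N$ sites.
\end{itemize}

As in \cite{LL,DM}, we start from a tau function written as a sum over subsets of the spectrum. The classical way to evaluate such a sum needs the asymptotics of the norming constants and a separation of the eigenvalues (cf.\ \cite{Rakhmanov}), and neither is available for general data. Instead we take two copies of the sum, at two points of space-time, and exchange the parts of the two subsets that lie in an arc. The norming constants cancel, and so does the interaction of the eigenvalues inside the arc. The resulting inequality gives \eqref{eq:veff} and also determines the limit. Exchanges between two copies of a system are familiar in statistical mechanics, for example from \cite{Sheffield}. The description of hydrodynamic solutions by height functions comes from \cite{DSY,HD}.

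We obtain no rate of convergence and do not study fluctuations. The focusing equation is not covered either, since the argument needs positive terms in the tau function.

\begin{remark}
It is convenient to use $a_n=e^{2it}R_n$, for which \eqref{eq:IDNLS} reads
\begin{equation}
 \dot a_n=i(1-|a_n|^2)(a_{n+1}+a_{n-1}).
 \label{eq:a}
\end{equation}
The densities and currents below are the same for $a$ and for $R$.
\end{remark}

\section{Spectral transform and conservation laws for the defocusing IDNLS}
\label{sec:known}

The material of this section is known. We refer to \cite{Simon} for orthogonal polynomials and to \cite{Nenciu,KN} for their relation with \eqref{eq:a}. Short computations are included in order to fix the signs. We identify $\theta\in\T=\mathbb R/2\pi\mathbb Z$ with $z=e^{i\theta}$. Set
\[
 m_n=-\log(1-|a_n|^2),\qquad J_n=2\,\mathrm{Im}(\bar a_na_{n+1}).
\]

\begin{proposition}
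\label{prop:solv}
If $|a_n(0)|\le1$ for all $n$, then \eqref{eq:a} has a unique global solution in $\ell^\infty$, and each of the conditions $|a_n|<1$, $|a_n|=1$ is preserved. If two such initial values agree for $|n|<L$, then
\begin{equation}
 |a_n(t)-\tilde a_n(t)|\le 2e^{C|t|+|n|-L}
 \label{eq:speed}
\end{equation}
with an absolute constant $C$.
\end{proposition}

\begin{proof}
The vector field is locally Lipschitz on $\ell^\infty$, and
\[
 \frac{d}{dt}(1-|a_n|^2)=(J_n-J_{n-1})(1-|a_n|^2).
\]
So the sign of $1-|a_n|^2$ is constant and the solution is global. Gronwall's inequality for $\sup_n e^{-|n|}|a_n-\tilde a_n|$ gives \eqref{eq:speed}.
\end{proof}

\subsection{Finite chains}

A \textit{finite chain} is a sequence $a_0,\dots,a_M$ with $a_0=1$, $|a_M|=1$ and $|a_n|<1$ for $0<n<M$. Its end values do not move, so it evolves by itself. By Verblunsky's theorem there is a positive measure $\mu=\sum_{i=1}^M w_i\delta_{z_i}$ with $M$ atoms on the circle whose monic orthogonal polynomials satisfy $P_n(0)=a_n$. Here $P_M=\prod(z-z_i)$.

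We use the inner product $\langle f,g\rangle=\int f\bar g\,d\mu$ and put
\[
 p_n=P_n/\|P_n\|,\quad p_n^*(z)=z^n\overline{p_n(1/\bar z)},\quad
 r_n=(1-|a_n|^2)^{1/2}=\|P_n\|/\|P_{n-1}\|.
\]
The Szeg\H{o} recursion is
\begin{equation}
 zp_n=r_{n+1}p_{n+1}-a_{n+1}p_n^*,\qquad p_n^*=r_np_{n-1}^*+\bar a_np_n,
 \label{eq:szego}
\end{equation}
where $r_Mp_M$ is read as $0$ in $L^2(\mu)$. Moreover $\langle q,p_n^*\rangle=\|P_n\|\,q(0)$ if $\deg q\le n$. Let $\Pi_n$ be the orthogonal projection onto the polynomials of degree less than $n$.

Now replace $\mu$ by $\mu_t=e^{-tv_0}\mu$. Differentiating the orthogonality relations gives $\dot P_n=\Pi_n(v_0P_n)$. Since $v_0=-i(z-z^{-1})$, we get
\[
 \dot a_n=r_n\langle v_0p_n,p_{n-1}^*\rangle=ir_n^2(a_{n+1}+a_{n-1}).
\]
Thus $\mu_t$ represents the solution of \eqref{eq:a}. For $n<M$ set
\[
 h_n=-\log\|P_n\|^2,\quad \rho_n=|p_n|^2\mu_t,\quad
 \nu_n=\sum_{k<n}\rho_k,\quad j_n=2r_n\,\mathrm{Im}(p_n\bar p_{n-1})\,\mu_t .
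\]
Each $\rho_n$ is a probability measure, and $\int z\,d\rho_n=-\bar a_na_{n+1}$.

For $S\subset\{1,\dots,M\}$ put
\[
 W_t(S)=\prod_{i<l,\ i,l\in S}|z_i-z_l|^2\ \prod_{i\in S}w_ie^{-tv_0(z_i)}.
\]
Heine's formula for Toeplitz determinants says that
\begin{equation}
 D_n(t):=\sum_{|S|=n}W_t(S)=\exp\Bigl(-\sum_{k<n}h_k(t)\Bigr),\qquad 0\le n\le M.
 \label{eq:heine}
\end{equation}
The random $n$-point set $S$ with law $W_t/D_n(t)$ will be called \textit{the ensemble at $(n,t)$}. It is determinantal. Its kernel is the matrix $(\Pi_{il})$ of $\Pi_n$ in the orthonormal basis of $L^2(\mu_t)$ formed by the normalized indicators of the atoms. So $\chi=\sum_{i\in S}\delta_{z_i}$ satisfies $\E\chi=\nu_n$, and
\begin{equation}
 \mathrm{Cov}(1_{i\in S},1_{l\in S})=\delta_{il}\Pi_{ii}-|\Pi_{il}|^2,\qquad
 \sum_{i,l}|\mathrm{Cov}(1_{i\in S},1_{l\in S})|\le 2M.
 \label{eq:cov}
\end{equation}
In particular
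\[
 \mathrm{Cov}\Bigl(\int f\,d\chi,\int z\,d\chi\Bigr)
 =\mathrm{tr}\,\Pi_nf(1-\Pi_n)z\Pi_n=r_n\langle fp_n,p_{n-1}\rangle .
\]
The time derivative of $\int f\,d\nu_n$ is $-\mathrm{Cov}(\int f\,d\chi,\int v_0\,d\chi)$. Altogether we have
\begin{align}
 &h_n-h_{n-1}=m_n, && \dot h_n=\int v_0\,d\rho_n=-J_n, \label{eq:h}\\
 &\nu_{n+1}-\nu_n=\rho_n, && \dot\nu_n=-j_n,\qquad |j_n|\le\rho_n+\rho_{n-1}. \label{eq:nu}
\end{align}

\subsection{The infinite lattice}

Let $k\ge0$ and $|n-n'|\le1$. One can compute $\langle z^kp_n,p_{n'}\rangle$ by applying \eqref{eq:szego} repeatedly and discarding the terms of degree less than $n'$. Hence, away from the ends of the chain, the $k$-th moments of $\rho_n$ and $j_n$ are universal polynomials in $a_{n+l},\bar a_{n+l},r_{n+l}$ with $|l|\le k+2$. These polynomials do not change under $a\mapsto e^{i\phi}a$, because \eqref{eq:szego} is preserved if $p_n^*$ is multiplied by $e^{-i\phi}$ at the same time.

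For a sequence on $\mathbb Z$ with $|a_n|<1$, we define $\rho_n$ and $j_n$ as the measures with these moments. They exist, since they are the weak limits of the measures of long finite chains cut out of the sequence. In operator terms, $\rho_n$ is the spectral measure at the site $n$ of the Lax matrix in CMV form. Being local identities, the conservation laws
\[
 \dot m_n=J_{n-1}-J_n,\qquad \dot\rho_n=j_n-j_{n+1}
\]
remain true. The $m_n$ and the moments of $\rho_n$ are the standard conserved densities of \eqref{eq:IDNLS}.

We define the \textit{height functions} $h_n(t)$, $\nu_n(t)$ on $\mathbb Z\times\mathbb R$ by \eqref{eq:h}, \eqref{eq:nu} and $h_0(0)=0$, $\nu_0(0)=0$. Their increments in $n$ are sums of densities. Their increments in $t$ are, up to sign, integrated currents.

\section{Main results}
\label{sec:main}

Let $\lambda=d\theta/2\pi$. A function $g$ on $\T$ is identified with the measure $g\lambda$. Set
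\[
 T\sigma(\theta)=2\int\log|e^{i\theta}-e^{i\theta'}|\,d\sigma(\theta').
\]
This operator multiplies the Fourier coefficient $\hat\sigma(k)$ by $-1/|k|$ for $k\ne0$ and kills the constants. We write $\D$ for the multiplier $|k|$. A real measure $\sigma$ has \textit{finite energy} if the logarithmic kernel is integrable for $|\sigma|\otimes|\sigma|$. In that case
\begin{equation}
 \mathcal E(\sigma):=-\int T\sigma\,d\sigma=\sum_{k\ne0}\frac{|\hat\sigma(k)|^2}{|k|}.
 \label{eq:energy}
\end{equation}

We describe solutions of \eqref{eq:GHD}-\eqref{eq:veff} through their height functions.

\begin{definition}
For each $p=(x,t)\in\mathbb R^2$, let $h(p)$ be a real number and $\nu(p)$ a real measure on $\T$ of total mass $x$, with $\nu(0,0)=0$. The pair $(h,\nu)$ is an \emph{ordered solution} if the following conditions hold.
\begin{enumerate}
\item[\upshape(O1)] For some $c>0$, we have $\nu(x',t')\ge\nu(x,t)$ whenever $x'-x\ge c|t'-t|$.
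\item[\upshape(O2)] $h$ is nondecreasing in $x$ and uniformly Lipschitz in $t$, and $\partial_th=\partial_x\int v_0\,d\nu$ in the sense of distributions.
\item[\upshape(O3)] $h(x',t)-h(x,t)+T\bigl(\nu(x',t)-\nu(x,t)\bigr)\ge0$ on $\T$ if $x<x'$.
\item[\upshape(O4)] Put $\Phi(p)=h(p)+T\nu(p)-tv_0$. Then for all $p,p'$
\[
 \bigl(\Phi(p)-\Phi(p')\bigr)\bigl(\nu(p)-\nu(p')\bigr)\ge0\quad\text{as a measure on }\T.
\]
\end{enumerate}
It has the initial value $(m^\circ,\rho^\circ)$ if $h(x,0)=\int_0^xm^\circ$ and $\nu(x,0)=\int_0^x\rho^\circ$.
\end{definition}

By (O1), $|\nu(p)|\le\nu(y,0)-\nu(-y,0)$ for large $y$. By (O3) the measure on the right has a bounded potential. Hence $\nu(p)$ has finite energy and $\Phi(p)$ is a bounded Borel function defined everywhere on $\T$, so (O4) makes sense.

\begin{remark}
Let $(m,\rho,v)$ be a $C^1$ solution of \eqref{eq:GHD}-\eqref{eq:veff} such that $\rho$ has a positive density, $v$ is bounded and $m+T\rho\ge0$. Then its height functions form an ordered solution. Indeed, for fixed $\theta$, both $\Phi$ and the density of $\nu$ are nondecreasing in $x$ and constant along the curves $\dot x=v$, which gives {\upshape(O4)}. So the limit in the next theorem is the classical solution whenever there is one.
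\end{remark}

Let $N$ run through a sequence of positive numbers tending to infinity. For each $N$ let $R^N$ be a solution of \eqref{eq:IDNLS} with $|R^N_n(0)|<1$ for all $n$. We rescale its height functions:
\[
 h^N(x,t)=N^{-1}h_{\lfloor Nx\rfloor}(Nt),\qquad
 \nu^N(x,t)=N^{-1}\nu_{\lfloor Nx\rfloor}(Nt).
\]
Convergence of measures always means weak convergence.

\begin{theorem}
\label{thm:main}
Assume that for every $x$
\begin{equation}
 h^N(x,0)\to\int_0^xm^\circ(y)\,dy,\qquad \nu^N(x,0)\to\int_0^x\rho^\circ(y)\,dy,
 \label{eq:initial}
\end{equation}
where $m^\circ\in L^1_{\rm loc}(\mathbb R)$ and $\rho^\circ$ is a measurable family of probability measures.
\begin{enumerate}
\item[\upshape(i)] There is an ordered solution $(h,\nu)$ with the initial value $(m^\circ,\rho^\circ)$. It is unique, apart from the values of $h(\cdot,t)$ at its jumps.
\item[\upshape(ii)] For all $(x,t)$ we have $\nu^N(x,t)\to\nu(x,t)$. If $h(\cdot,t)$ is continuous at $x$, then also $h^N(x,t)\to h(x,t)$.
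\item[\upshape(iii)] For almost every $(x,t)$, the derivatives $m=\partial_xh$ and $\rho=\partial_x\nu$ exist and $\partial_t\nu=-v\rho$. Here $|v|\le2$, and $v$ is the only element of $L^\infty(\rho)$ that satisfies \eqref{eq:veff} and $\int v\,d\rho=0$.
\end{enumerate}
\end{theorem}

In particular \eqref{eq:GHD} holds in the sense of distributions. We do not exclude that the measure $\partial_xh$ acquires a singular part. Such a part is included in $m$ in \eqref{eq:GHD} and omitted in \eqref{eq:veff}. It is absent in Theorem~\ref{thm:longtime}(ii) and Theorem~\ref{thm:gibbs}.

Next we consider a single solution.

\begin{theorem}
\label{thm:longtime}
Let $|R_n(0)|<1$ for all $n$, and assume that the limits
\[
 m_\pm=\lim_{N\to\infty}\frac1N\sum_{n=1}^Nm_{\pm n}(0)<\infty,\qquad
 \rho_\pm=\lim_{N\to\infty}\frac1N\sum_{n=1}^N\rho_{\pm n}(0)
\]
exist. Let $(h,\nu)$ be the ordered solution whose initial value is $(m_\pm,\rho_\pm)$ for $\pm x>0$. As $t\to\infty$ and $n/t\to\xi$,
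\[
 t^{-1}\nu_n(t)\to\nu(\xi,1),\qquad t^{-1}h_n(t)\to h(\xi,1),
\]
the latter provided that $h(\cdot,1)$ is continuous at $\xi$.
\begin{enumerate}
\item[\upshape(i)] If $(m_+,\rho_+)=(m_-,\rho_-)=(m,\rho)$, then $t^{-1}\int_0^tj_0(s)\,ds\to v\rho$, with $v$ given by \eqref{eq:veff}.
\item[\upshape(ii)] Suppose that the $R_n(0)$ are independent, with one rotation invariant law for $n>0$ and another for $n\le0$, and that $0<\E m_n(0)<\infty$. Then the assumption holds almost surely, and $h(\xi,1)=\int\Phi\,d\lambda$, where $\Phi\in H^1(\T)$ is the unique solution of
\begin{equation}
 \D\Phi+\frac{\max(\Phi,0)}{m_+}+\frac{\min(\Phi,0)}{m_-}=\xi-2\sin\theta .
 \label{eq:wall}
\end{equation}
\end{enumerate}
\end{theorem}

The moments of $\rho_n$ are continuous local functions of $R$. So the assumption holds if on each half-line $R(0)$ is periodic, or almost periodic with supremum less than $1$, or a typical sample of a stationary process with $\E m_n<\infty$.

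Finally we turn to local equilibrium. Let $N\ge2$ be an integer. On $N$-periodic sequences we use the Liouville measure
\[
 d\Lambda_N=\prod_{n=1}^N\frac{d^2R_n}{\pi(1-|R_n|^2)} .
\]
A \textit{profile} is a positive continuous function $\eta(x,\theta)$ of period $1$ in $x$. As in \cite{Spohn}, it determines a pressure and a chemical potential by
\begin{equation}
 \beta(x)=\int\eta(x,\cdot)\,d\lambda,\qquad V(x,\cdot)=T\eta(x,\cdot)-\log\eta(x,\cdot).
 \label{eq:TBA}
\end{equation}
The \textit{local generalized Gibbs state} of $\eta$ is the probability measure
\[
 \mathbb P_N[\eta]=\frac{e^{-H_N[\eta]}}{Z_N[\eta]}\,\Lambda_N,\qquad
 H_N[\eta]=\sum_{n=1}^N\Bigl(\beta(n/N)\,m_n+\int V(n/N,\cdot)\,d\rho_n\Bigr).
\]

\begin{theorem}
\label{thm:gibbs}
Let $\eta^\circ$ be a profile and let $R^N(0)$ have the law $\mathbb P_N[\eta^\circ]$.
\begin{enumerate}
\item[\upshape(i)] Almost surely \eqref{eq:initial} holds, with a deterministic limit. There are profiles $\eta^t$, equal to $\eta^\circ$ at $t=0$, such that the ordered solution satisfies $\rho=\eta^t\,(m+T\rho)$.
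\item[\upshape(ii)] For every $t$, the relative entropy of the law of $R^N(Nt)$ with respect to $\mathbb P_N[\eta^t]$ is $o(N)$.
\item[\upshape(iii)] Assume that $\eta^\circ$ is smooth. Let $F$ be a continuous function of finitely many variables in the closed unit disc, and let $\varphi\in C[0,1]$. Then
\[
 \frac1N\sum_{n=1}^N\varphi(n/N)\,F\bigl(R^N_{n+\cdot}(Nt)\bigr)\to\int_0^1\varphi(x)\langle F\rangle_{x,t}\,dx
\]
in probability. Here $\langle\cdot\rangle_{x,t}$ is the unique Gibbs state on $\mathbb Z$ with the constant parameters $\beta,V$ determined by $\eta^t(x,\cdot)$.
\end{enumerate}
\end{theorem}

The three theorems are proved at the ends of \S\ref{sec:unique}, \S\ref{sec:elliptic} and \S\ref{sec:gibbs} respectively.

\section{Inequalities for finite chains}
\label{sec:ineq}

Throughout this section we fix a finite chain and indices $0\le n,n'<M$. No constant depends on the chain.

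\subsection{Exchange on an arc}

Let $S$ and $S'$ be independent samples of the ensembles at $(n,t)$ and $(n',t')$. Let $\chi$ and $\chi'$ be their counting measures, and put
\[
 \tau=\chi-\chi',\quad \sigma=\E\tau=\nu_n(t)-\nu_{n'}(t'),\quad
 g=h_n(t)-h_{n'}(t')-(t-t')v_0 .
\]

\begin{lemma}
\label{lem:exchange}
For an arc $I\subset\T$ set
\[
 X_I=\int_Ig\,d\tau+2\int_I\int_{\T\setminus I}\log|e^{i\theta}-e^{i\theta'}|\,d\tau(\theta')\,d\tau(\theta).
\]
Then $\E X_I\ge-\log(M+1)$.
\end{lemma}

\begin{proof}
For a subset $S$ of any size define
\[
 \pi(S)=W_t(S)\,e^{(|S|-n)h_n(t)}/D_n(t).
\]
The sequence $h_k(t)$ is nondecreasing, because $m_k\ge0$. Therefore \eqref{eq:heine} gives
\begin{equation}
 \sum_{|S|=l}\pi(S)\le1\qquad(0\le l\le M).
 \label{eq:concave}
\end{equation}
On the sets of size $n$, $\pi$ is the law of the ensemble. Define $\pi'$ from $(n',t')$ in the same way.

Let $(\tilde S,\tilde S')$ be obtained from $(S,S')$ by exchanging the points that lie in $I$. We compare $\pi(S)\pi'(S')$ with $\pi(\tilde S)\pi'(\tilde S')$. Each $w_i$ appears equally often in the two products. So does each $|z_i-z_l|^2$ for which $z_i$ and $z_l$ are both in $I$ or both outside $I$. Let $s_i$ and $s_i'$ be the indicators of $S$ and $S'$. If $z_i\in I$ and $z_l\notin I$, the two exponents of $|z_i-z_l|^2$ differ by
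\[
 s_is_l+s_i's_l'-s_i's_l-s_is_l'=(s_i-s_i')(s_l-s_l').
\]
The exponential factors contribute $e^{(s_i-s_i')g(z_i)}$ to the quotient for each $z_i\in I$. Hence
\[
 \pi(\tilde S)\pi'(\tilde S')=e^{-X_I}\,\pi(S)\pi'(S').
\]
The exchange is injective and preserves $|S|+|S'|$. Summing over $|S|=n$, $|S'|=n'$ and using \eqref{eq:concave}, we get $\E e^{-X_I}\le M+1$. Now apply Jensen's inequality.
\end{proof}

Averaging over the position of the arc removes the singularity of the logarithm. Let $f\ge0$ be continuous on $\T$, let $0<\ell<1$, and let $I_\phi$ be the arc of length $\ell$ with center $\phi$. Put
\begin{align*}
 f_\ell(\theta)&=\frac1\ell\int_\T f(\phi)\,1_{I_\phi}(\theta)\,d\phi,\\
 k_\ell(\theta,\theta')&=2\log|e^{i\theta}-e^{i\theta'}|\cdot
 \frac1\ell\int_\T f(\phi)\,1_{I_\phi}(\theta)\,1_{\T\setminus I_\phi}(\theta')\,d\phi .
\end{align*}
The last factor of $k_\ell$ is continuous and is at most $\|f\|_\infty\min(1,d/\ell)$, where $d$ is the distance from $\theta$ to $\theta'$. It equals $f_\ell(\theta)$ if $d>\ell$. Thus $k_\ell$, extended by $0$ to the diagonal, is continuous on $\T^2$.

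\begin{proposition}
\label{prop:exchange}
There is a constant $C_{f,\ell}$ such that
\[
 \int f_\ell\,g\,d\sigma+\iint k_\ell\,d\sigma\,d\sigma\ge-C_{f,\ell}\,M .
\]
\end{proposition}

\begin{proof}
Integrate the inequality of Lemma~\ref{lem:exchange} for $I_\phi$ against $\ell^{-1}f(\phi)\,d\phi$. This gives the assertion with $\E\iint k_\ell\,d\tau\,d\tau$ as the second term. By \eqref{eq:cov} and independence, that expectation differs from $\iint k_\ell\,d\sigma\,d\sigma$ by at most $4M\|k_\ell\|_\infty$.
\end{proof}

\subsection{A lower bound for potentials}

The next lemma is a finite form of the Thouless formula and of the nonnegativity of the Lyapunov exponent.

\begin{lemma}
\label{lem:thouless}
If $n\le n'$ and $|\zeta|<1$, then at any fixed time
\[
 h_{n'}-h_n+2\int\log|z-\zeta|\,d(\nu_{n'}-\nu_n)(z)\ge-\frac{C}{1-|\zeta|}.
\]
\end{lemma}

\begin{proof}
The zeros of $P_n$ are the eigenvalues of $\Pi_nz\Pi_n$ on the range of $\Pi_n$. On this range the contractions $(\Pi_nz\Pi_n)^k$ and $\Pi_nz^k\Pi_n$ agree on the polynomials of degree less than $n-k$. Their traces therefore differ by at most $2k$. Expanding $\log|1-\bar\zeta z|$ in a power series, we obtain
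\[
 \log|p_n^*(\zeta)|^2=h_n+2\int\log|z-\zeta|\,d\nu_n(z)+O\bigl((1-|\zeta|)^{-1}\bigr).
\]
We also have $|p_n(\zeta)|\le|p_n^*(\zeta)|$ and the Christoffel-Darboux formula
\[
 (1-|\zeta|^2)\sum_{k\le n}|p_k(\zeta)|^2=|p_n^*(\zeta)|^2-|\zeta p_n(\zeta)|^2 .
\]
Its left-hand side increases with $n$, so $(1-|\zeta|^2)|p_n^*(\zeta)|^2\le|p_{n'}^*(\zeta)|^2$. The lemma follows by taking logarithms.
\end{proof}

\section{Scaling limits}

\begin{proposition}
\label{prop:limit}
Assume \eqref{eq:initial}. Every subsequence has a further subsequence along which $(h^N,\nu^N)$ converges at each point of $\mathbb R^2$. The limit is an ordered solution with $c=2$.
\end{proposition}

\begin{proof}
\textit{Reduction to finite chains.} Put $L=\lfloor N^{3/2}\rfloor$ and replace $R^N_{\pm L}(0)$ by $1$. The sites $-L,\dots,L$ then form a finite chain with
\[
 M=2L=o(N^2).
\]
By \eqref{eq:speed}, the replacement changes the solution by $o(1)$, uniformly for $|n|,|t|=O(N)$. By locality the same is true of $J_n$ and of each moment of $\rho_n$ and $j_n$. The values $m_n(0)$ are unchanged in this range. So the limits of $h^N$ and $\nu^N$ are not affected, and we may apply \S\ref{sec:ineq}. The normalization of the height functions plays no role there, since only their differences appear.

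\textit{Compactness.} By \eqref{eq:nu}, the total variation of $\nu^N(x,t)-\nu^N(x',t')$ is at most $|x-x'|+2|t-t'|+N^{-1}$. So a subsequence converges locally uniformly to some $\nu$. By \eqref{eq:h}, $h^N$ is nondecreasing in $x$ and $2$-Lipschitz in $t$, and it converges at $t=0$. Helly's theorem at the rational times gives a subsequence that converges everywhere to some $h$.

\textit{Conditions} (O1)-(O3). The mass of $\nu(x,t)$ is $x$. The inequality $|\dot\nu_n|\le\nu_{n+1}-\nu_{n-1}$ becomes
\[
 \Bigl|\partial_t\int f\,d\nu\Bigr|\le2\,\partial_x\int f\,d\nu
\]
for continuous $f\ge0$, which is (O1) with $c=2$. The identity $\dot h_n=\int v_0\,d(\nu_{n+1}-\nu_n)$ gives (O2). For $x<x'$ and $|\zeta|<1$, Lemma~\ref{lem:thouless} yields
\[
 h(x',t)-h(x,t)+2\int\log|z-\zeta|\,d\bigl(\nu(x',t)-\nu(x,t)\bigr)(z)\ge0 .
\]
The left-hand side is upper semicontinuous in $\zeta\in\mathbb C$. So the inequality extends to $|\zeta|=1$, which is (O3).

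\textit{Condition} (O4). Let $p=(x,t)$, $p'=(x',t')$ and $\sigma=\nu(p)-\nu(p')$. Divide the inequality of Proposition~\ref{prop:exchange} by $N^2$. The rescaled measures have bounded total variation, and $f_\ell$, $k_\ell$ are continuous. In the limit we get
\[
 \int f_\ell\,\bigl(h(p)-h(p')-(t-t')v_0\bigr)\,d\sigma+\iint k_\ell\,d\sigma\,d\sigma\ge0 .
\]
By (O1) and (O3), $\sigma$ has finite energy. Hence we may let $\ell\to0$ by dominated convergence. The result is $\int f\,(\Phi(p)-\Phi(p'))\,d\sigma\ge0$ for every continuous $f\ge0$.
\end{proof}

\section{The effective velocity}

\begin{proposition}
\label{prop:velocity}
Every ordered solution satisfies {\upshape(iii)} of Theorem~\ref{thm:main}, with the bound $|v|\le c$.
\end{proposition}

\begin{proof}
By (O1) and the normalization of the mass, $\nu$ is Lipschitz in total variation. Apply Rademacher's theorem to $\int f\,d\nu$ for a countable dense set of $f$. It shows that $\nu$ is weakly differentiable almost everywhere. By (O1) again, $\rho=\partial_x\nu$ is a probability measure and $\partial_t\nu=-v\rho$, where $|v|\le c$ and $\int v\,d\rho=0$.

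By (O2), $h$ has locally bounded variation on every line. For each rational $b$, its derivative in the direction $(b,1)$ therefore exists almost everywhere. By Fubini's theorem this derivative is the density of the absolutely continuous part of $b\,\partial_xh+\partial_th$, that is, $bm+\int v_0\,d\rho$. Fix a point $p$ at which all these derivatives exist and have the stated values.

For fixed $\theta$, $T\sigma(\theta)$ is upper semicontinuous as a function of the positive measure $\sigma$. So (O3) gives
\[
 \gamma:=m+T\rho\ge0,
\]
and $\rho$ has a bounded potential. Put $\omega=v_0-\int v_0\,d\rho+T(v\rho)$. Then \eqref{eq:veff} reads $\gamma v=\omega$.

Let $b$ be rational. As $\varepsilon\downarrow0$,
\[
 \sigma_\varepsilon=\varepsilon^{-1}\bigl(\nu(p+\varepsilon(b,1))-\nu(p)\bigr)\to(b-v)\rho,
\]
with bounded total variation. For a real trigonometric polynomial $q$ and a measure $\sigma$ of finite energy,
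\[
 \int q^2\,T\sigma\,d\sigma=-\mathcal E(q\sigma)
 +\iint\bigl(q(\theta)-q(\theta')\bigr)^2\log|e^{i\theta}-e^{i\theta'}|\,d\sigma\,d\sigma .
\]
The last kernel is continuous, and $\mathcal E$ is lower semicontinuous by \eqref{eq:energy} and Fatou's lemma. So the left-hand side is upper semicontinuous along $\sigma_\varepsilon$. Integrating (O4) against $\varepsilon^{-2}q^2$ and letting $\varepsilon\downarrow0$, we find
\[
 \int q^2\,(b\gamma-\omega)(b-v)\,d\rho\ge0 .
\]
Consequently, for $\rho$-almost every $\theta$, we have $(b\gamma-\omega)(b-v)\ge0$ for all rational $b$. Letting $b$ tend to $v(\theta)$ from both sides gives $\gamma v=\omega$.

If $u$ is the difference of two bounded solutions, then $\gamma u=T(u\rho)$, and so $\int\gamma u^2\,d\rho+\mathcal E(u\rho)=0$. Both terms are nonnegative. Since $u\rho$ has mass zero, \eqref{eq:energy} gives $u\rho=0$.
\end{proof}

\section{Uniqueness}
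\label{sec:unique}

\subsection{Comparison of two ordered solutions}

\begin{proposition}
\label{prop:unique}
Let $(h,\nu)$ and $(\tilde h,\tilde\nu)$ be ordered solutions with the same initial value, with $m^\circ\in L^1_{\rm loc}$. Then $\nu=\tilde\nu$, and for each $t$ the functions $h(\cdot,t)$ and $\tilde h(\cdot,t)$ agree except at their jumps.
\end{proposition}

\begin{proof}
Take a constant $c$ that is valid for both solutions. Fix $p=(x,t)$ with $t\neq0$, and put
\[
 y_\pm=x\pm c|t|,\qquad \kappa=\nu(y_+,0)-\nu(y_-,0),\qquad \Phi_y=\Phi(y,0).
\]
For $y<y'$, (O3) and the upper bound of the kernel give
\[
 0\le\Phi_{y'}-\Phi_y\le\int_y^{y'}(m^\circ+2\log2).
\]
So $\Phi_y(\theta)$ is continuous in $y$.

Let $Y$ be a countable dense subset of $[y_-,y_+]$ containing $y_\pm$. By (O1), the measures $\nu(p)$, $\tilde\nu(p)$ and $\nu(y,0)$ $(y\in Y)$ can be written as $\nu(y_-,0)$ plus $u\kappa$, $\tilde u\kappa$ and $u_y\kappa$ respectively, with densities in $[0,1]$. We take $u_{y_-}=0$ and $u_{y_+}=1$. By (O4), for $\kappa$-almost every $\theta$ and all $y\in Y$,
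\[
 (\Phi(p)-\Phi_y)(u-u_y)\ge0,\qquad(\tilde\Phi(p)-\Phi_y)(\tilde u-u_y)\ge0 .
\]
Fix such a $\theta$ and suppose that $u<\tilde u$ there. If $u_y>u$, then $\Phi(p)\le\Phi_y$. If $u_y\le u$, then $u_y<\tilde u$, and so $\Phi_y\le\tilde\Phi(p)$. The first case occurs at $y_+$ and the second at $y_-$. Since the interval is connected, some $y$ lies in the closures of both subsets of $Y$. At this point $\Phi(p)\le\Phi_y\le\tilde\Phi(p)$.

The case $u>\tilde u$ is symmetric. Hence $(\Phi(p)-\tilde\Phi(p))(u-\tilde u)\ge0$ almost everywhere for $\kappa$. The measure $\sigma=\nu(p)-\tilde\nu(p)$ has mass zero, so
\[
 0\le\int\bigl(h(p)-\tilde h(p)+T\sigma\bigr)\,d\sigma=-\mathcal E(\sigma).
\]
Thus $\sigma=0$. Now (O2) shows that $h(\cdot,t)=\tilde h(\cdot,t)$ almost everywhere for each $t$. Both functions are monotone, and the assertion follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

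Propositions~\ref{prop:limit} and \ref{prop:unique} give (i). They also show that all subsequential limits coincide at the points named in (ii), which proves (ii). Part (iii) is Proposition~\ref{prop:velocity} with $c=2$. \qed

\section{Reduction to an equation on the circle}
\label{sec:elliptic}

\subsection{Initial values with bounded occupation}

For real $u,w\in H^1(\T)$ we have
\[
 \int w\,\D u\,d\lambda=\iint\frac{(u(\theta)-u(\theta'))(w(\theta)-w(\theta'))}{|e^{i\theta}-e^{i\theta'}|^2}\,d\lambda\,d\lambda .
\]
Let $b$ be measurable with $0<c_1\le b\le c_2$. Taking $w=\max(u,0)$, we see that $(\D+b)u\le0$ implies $u\le0$. The operator $\D+b\colon H^1\to L^2$ is invertible, and comparison with constants gives
\begin{equation}
 \|(\D+b)^{-1}g\|_\infty\le c_1^{-1}\|g\|_\infty,\qquad
 c_2^{-1}\le(\D+b)^{-1}1\le c_1^{-1}.
 \label{eq:comparison}
\end{equation}

Suppose that a probability measure $\rho$ satisfies $\rho=\eta\gamma$, where $\gamma=m+T\rho$ and $c_1\le\eta\le c_2$. The function $\eta$ is called the \textit{occupation}. We have $T\rho\in L^2$, hence $\rho\in L^2$ and $\gamma\in H^1$. Since $\D\gamma=1-\rho$, it follows that
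\begin{equation}
 \gamma=(\D+\eta)^{-1}1,\qquad m=\int\gamma\,d\lambda,\qquad\rho=\eta\gamma .
 \label{eq:state}
\end{equation}
Thus $\eta$ determines the state $(m,\rho)$.

Assume that the initial value has a measurable occupation $\eta^\circ(x,\theta)\in[c_1,c_2]$, and let $\gamma^\circ$ be the corresponding $\gamma$. By \eqref{eq:comparison}, $y\mapsto\Phi_y(\theta)=\int_0^y\gamma^\circ(x,\theta)\,dx$ is a bi-Lipschitz bijection of $\mathbb R$. Define $G$ by
\begin{equation}
 G\bigl(\theta,\Phi_y(\theta)\bigr)=\int_0^y(\eta^\circ\gamma^\circ)(x,\theta)\,dx .
 \label{eq:G}
\end{equation}
The difference quotients of $G(\theta,\phi)$ in $\phi$ lie in $[c_1,c_2]$.

\begin{proposition}
\label{prop:elliptic}
For an ordered solution with such an initial value, $\Phi=\Phi(x,t)$ is the unique solution in $H^1(\T)$ of
\begin{equation}
 \D\Phi+G(\theta,\Phi)=x-2t\sin\theta .
 \label{eq:elliptic}
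\end{equation}
It is Lipschitz in $(x,t)$, uniformly in $\theta$, and $h=\int\Phi\,d\lambda$, $\nu=G(\theta,\Phi)$.

If $\eta^\circ$ is a profile, then so is $\eta^t(x,\theta)=\partial_\phi G(\theta,\Phi(x,t)(\theta))$, and it is the occupation at time $t$. In this case
\begin{equation}
 \mathcal S=\int_0^1\!\!\int(1-\log\eta^t)\,d\rho\,dx
 \label{eq:S}
\end{equation}
does not depend on $t$.
\end{proposition}

\begin{proof}
By (O1), $\nu(x,t)$ has a bounded density $u$. By (O4), for almost every $\theta$,
\[
 (\Phi-\Phi_y)\bigl(u-G(\theta,\Phi_y)\bigr)\ge0\qquad\text{for all rational }y.
\]
The numbers $\Phi_y(\theta)$ are dense in $\mathbb R$. Letting them tend to $\Phi(\theta)$ from both sides, we get $u=G(\theta,\Phi)$. The function $\Phi=h+Tu-tv_0$ is in $H^1$ and has mean $h$. Applying $\D$ to it gives \eqref{eq:elliptic}.

The difference $w$ of two solutions of \eqref{eq:elliptic}, taken at $(x,t)$ and $(x',t')$, satisfies
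\begin{equation}
 (\D+b)w=(x-x')-(t-t')v_0,
 \label{eq:difference}
\end{equation}
where $b\in[c_1,c_2]$ is a difference quotient of $G$. Uniqueness and the Lipschitz bound follow from \eqref{eq:comparison}.

Now let $\eta^\circ$ be a profile. By \eqref{eq:comparison} and \eqref{eq:state}, $\gamma^\circ$ is jointly continuous. Since $\partial_\phi G(\theta,\Phi_y(\theta))=\eta^\circ(y,\theta)$, the functions $\partial_\phi G$ and $\eta^t$ are continuous. In \eqref{eq:difference} with $t'=t$ and $x'\to x$, the coefficient $b$ tends uniformly to $\eta^t(x,\cdot)$. Hence $\partial_x\Phi=(\D+\eta^t)^{-1}1$ and $\rho=\eta^t\partial_x\Phi$. This means that $\eta^t$ is the occupation.

Periodicity of $\eta^\circ$ gives $G(\theta,\phi+\Phi_1(\theta))=G(\theta,\phi)+G(\theta,\Phi_1(\theta))$. By uniqueness for \eqref{eq:elliptic} it follows that $\Phi(x+1,t)=\Phi(x,t)+\Phi_1$. So $\eta^t$ is periodic. Finally, for fixed $\theta$ we substitute $\phi=\Phi(x,t)(\theta)$ in \eqref{eq:S}. The integral in $x$ becomes the integral of $(1-\log\partial_\phi G)\,\partial_\phi G$ over one period in $\phi$, which does not depend on $t$.
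\end{proof}

\subsection{Proof of Theorem~\ref{thm:longtime}}

Take $R^N=R$ for all $N$. Then \eqref{eq:initial} holds along every sequence $N\to\infty$. The first assertion follows from Theorem~\ref{thm:main} at the macroscopic time $1$, with $N=t$, and from the monotonicity of the height functions in $n$.

In case (i), $(h(x+y,t)-ym,\ \nu(x+y,t)-y\rho)$ is an ordered solution with the same initial value for each $y$. By uniqueness $\partial_x\nu=\rho$ everywhere. Then (O2) gives $h=mx+t\int v_0\,d\rho$, and Theorem~\ref{thm:main}(iii) gives $\nu=(x-tv)\rho$. It remains to recall that $\nu_0(t)=-\int_0^tj_0(s)\,ds$.

In case (ii) the limits exist almost surely by the ergodic theorem. They are the expectations of $m_n$ and $\rho_n$ for the two i.i.d.\ sequences. Rotating the measure of a finite chain by an angle $\phi$ multiplies $a_n$ by $e^{in\phi}$. This multiplication preserves the law of each sequence, so $\rho_\pm=\lambda$. Thus $\gamma^\circ=m_\pm$ and $\eta^\circ=1/m_\pm$ for $\pm x>0$, and $G(\theta,\phi)=\phi/m_\pm$ for $\pm\phi\ge0$. Equation \eqref{eq:elliptic} at $(\xi,1)$ is \eqref{eq:wall}. \qed

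\section{Propagation of local equilibrium}
\label{sec:gibbs}

\subsection{The partition function}

We need one result on the equilibrium states. It was found by Spohn \cite{Spohn} and by Grava and Mazzuca \cite{GM}; for proofs see \cite{GM,MM}. In our normalization it reads as follows. For a constant $\beta>0$ and a real trigonometric polynomial $V$, the free energy
\[
 \mathsf f(\beta,V)=-\lim_{N\to\infty}\frac1N\log\int
 \exp\Bigl(-\sum_{n=1}^N\Bigl(\beta m_n+\int V\,d\rho_n\Bigr)\Bigr)\,d\Lambda_N
\]
exists, and
\begin{equation}
 \mathsf f(\beta,V)=\frac{\partial}{\partial\beta}\,
 \min_{u\ge0,\ \int u\,d\lambda=\beta}\ \int\bigl(V-\tfrac12Tu+\log u-1\bigr)\,u\,d\lambda .
 \label{eq:free}
\end{equation}
For example $\mathsf f(\beta,0)=\log\beta$. For the supremum norm, $\mathsf f$ is $1$-Lipschitz in $V$ and the minimum is $\beta$-Lipschitz in $V$. So the result extends to continuous $V$. Since $\mathsf f$ is concave in $\beta$, it is jointly continuous.

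\begin{lemma}
\label{lem:Z}
For every profile $\eta$ we have $\log Z_N[\eta]=o(N)$.
\end{lemma}

\begin{proof}
Divide $[0,1]$ into short intervals. On each of them, approximate $V$ uniformly by a fixed trigonometric polynomial, and bound $\beta$ above and below by constants. A uniform error $\varepsilon$ in $V$ changes $\log Z_N$ by at most $\varepsilon N$, and $Z_N$ is monotone in $\beta$ because $m_n\ge0$.

After these replacements the interaction between different sites is bounded and has finite range. So we can cut the lattice into the corresponding blocks, and close each block periodically, at a cost $O(1)$ in $\log Z_N$. Refining the division, we conclude that
\[
 N^{-1}\log Z_N[\eta]\to-\int_0^1\mathsf f\bigl(\beta(x),V(x,\cdot)\bigr)\,dx .
\]
The functional in \eqref{eq:free} is convex by \eqref{eq:energy}. By \eqref{eq:TBA}, its derivative $V-Tu+\log u$ vanishes at $u=\eta(x,\cdot)$. So $\eta(x,\cdot)$ minimizes it among all $u\ge0$, with no constraint on the mass. The constrained minimum is therefore smallest at $\beta=\beta(x)$, and $\mathsf f(\beta(x),V(x,\cdot))=0$.
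\end{proof}

\subsection{Proof of Theorem~\ref{thm:gibbs}}

(i) For any profile $\eta$, Lemma~\ref{lem:Z} gives
\begin{equation}
 \E\exp\bigl(H_N[\eta^\circ]-H_N[\eta]\bigr)=Z_N[\eta]/Z_N[\eta^\circ]=e^{o(N)},
 \label{eq:tilt}
\end{equation}
where both functions are evaluated at $R^N(0)$. Fix a countable dense set of profiles that contains $\eta^\circ/2$. By Markov's inequality and the Borel-Cantelli lemma, almost surely
\begin{equation}
 \limsup_{N\to\infty}N^{-1}\bigl(H_N[\eta^\circ]-H_N[\eta]\bigr)\le0
 \label{eq:min}
\end{equation}
for all $\eta$ in this set. Fix such a sample.

The choice $\eta=\eta^\circ/2$ shows that $N^{-1}\sum_{n=1}^Nm_n$ is bounded. So along a subsequence of any given subsequence, the measures $N^{-1}\sum m_n\delta_{n/N}$ and $N^{-1}\sum\delta_{n/N}\otimes\rho_n$ converge, to $m(dx)$ and $dx\,\rho(x,d\theta)$ say. Put $d\Gamma=(m(dx)+T\rho\,dx)\,d\lambda$. By \eqref{eq:TBA} and the symmetry of $T$,
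\begin{equation}
 N^{-1}H_N[\eta]\to\iint\eta\,d\Gamma-\iint\log\eta\,d\rho\,dx .
 \label{eq:Hlimit}
\end{equation}
By \eqref{eq:min} and continuity, the right-hand side is smallest at $\eta=\eta^\circ$. Its first variation gives $\eta^\circ d\Gamma=d\rho\,dx$. Hence $m$ is absolutely continuous, and $(m,\rho)$ has the occupation $\eta^\circ$ for almost every $x$. By \eqref{eq:state} this determines the limit, so \eqref{eq:initial} holds. The rest of (i) is contained in Proposition~\ref{prop:elliptic}.

(ii) The flow preserves $\Lambda_N$, because the right-hand side of \eqref{eq:a} divided by $1-|a_n|^2$ does not involve $a_n$. The relative entropy in question is therefore equal to
\[
 \E\Bigl(H_N[\eta^t]\bigl(R^N(Nt)\bigr)-H_N[\eta^\circ]\bigl(R^N(0)\bigr)\Bigr)
 +\log\frac{Z_N[\eta^t]}{Z_N[\eta^\circ]} .
\]
The last term is $o(N)$ by Lemma~\ref{lem:Z}. By (i) and Theorem~\ref{thm:main}, we can apply \eqref{eq:Hlimit} at time $t$ as well as at time $0$. It shows that both Hamiltonians, divided by $N$, converge almost surely to the constant $\mathcal S$ of \eqref{eq:S}.

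It remains to check uniform integrability. Both quantities are bounded by $C+CN^{-1}\sum m_n$, and $\sum m_n$ is conserved. By \eqref{eq:tilt} with $\eta=\eta^\circ/2$, we have $\E\exp(\epsilon\sum m_n)\le e^{CN}$ for some $\epsilon>0$. Jensen's inequality gives $\E\exp(\epsilon N^{-1}\sum m_n)\le e^C$. This proves (ii).

(iii) This is the usual last step of the relative entropy method (\cite{Yau}). If $\eta^\circ$ is smooth, then so are $\gamma^\circ$ and $G$, by \eqref{eq:state} and \eqref{eq:G}. Repeated use of \eqref{eq:elliptic} shows that $\Phi$ is smooth in $\theta$. Hence so is the potential $V$ of $\eta^t$.

For fixed $x$, the $k$-th Fourier mode of $V$ gives an interaction of range $O(|k|)$ and size at most $|\hat V(k)|$, and $\sum k^2|\hat V(k)|<\infty$. A one-dimensional system with such an interaction and a finite single-site measure has exactly one Gibbs state (\cite[\S8.3]{Georgii}). Consequently, if $s\sum_nF(R_{n+\cdot})$ is subtracted from the Hamiltonian, the resulting change $\psi_x(s)$ of the limit of $N^{-1}\log Z_N$ is differentiable at $s=0$, with derivative $\langle F\rangle_{x,t}$ (\cite[Chap.~16]{Georgii}).

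Cutting into blocks as in Lemma~\ref{lem:Z}, we get
\[
 \frac1N\log\int\exp\Bigl(s\sum_{n=1}^N\varphi(n/N)F(R_{n+\cdot})\Bigr)\,d\mathbb P_N[\eta^t]
 \to\int_0^1\psi_x\bigl(s\varphi(x)\bigr)\,dx .
\]
The limit has the derivative $\int_0^1\varphi\,\langle F\rangle_{x,t}\,dx$ at $s=0$. Let $A_N$ be the event that the average in (iii) differs from this value by more than a fixed $\varepsilon>0$. By the exponential Chebyshev inequality, $\mathbb P_N[\eta^t](A_N)\le e^{-\delta N}$ for some $\delta>0$ and all large $N$. By the entropy inequality and (ii), the probability of $A_N$ under the law of $R^N(Nt)$ is at most $(\log2+o(N))/(\delta N)$, which tends to $0$. \qed

\end{document}
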